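\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{ass}{Assumption}
\newtheorem{exmp}{Example}[section]
\newtheorem{rem}{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}

\title{\bf Efficient Synthetic Controls with Confounding and Many Factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We derive an efficiency bound for treatment effects in confounded panels where the number of latent factors may be as large as the number of units. Ridge Synthetic Controls, nuclear norm regression and principal components are all M-estimators acting on singular values. We obtain the asymptotic variance of such estimators in closed form, without parametric assumptions. In Gaussian factor models with any number of factors of any strength, no estimator has smaller asymptotic variance than the inverse of the free Fisher information of the outcome spectrum. A weighted average of ridge Synthetic Controls attains this bound without knowledge of the factor structure. The usual estimators, even when optimally tuned, can be arbitrarily inefficient.
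\end{abstract}

\noindent{\it Keywords:} Synthetic Control, Panel Data, Weak Factors, Efficiency.\\
{\it JEL Codes:} C14, C33

\section{Introduction}

This paper asks how precisely a treatment effect can be estimated from a panel with unobserved confounders, and which estimator achieves that precision. A researcher can reweight control units, extract principal components, or complete the outcome matrix with a nuclear norm penalty. If the outcomes are a low-rank matrix plus independent noise, the benchmark for all of these methods is the variance of the noise. Imbens and Viviano (2023) argue for a richer model, with a few factors that drive selection and many others that do not. They leave open how the estimators compare in such a model, and how the comparison depends on weak factors.

We answer these questions for panels with comparable numbers of units and periods. Untreated outcomes are the sum of fixed effects, a confounding matrix of vanishing relative rank, and a component of unrestricted rank. The last component can contain so many weak factors that they cannot be estimated, although together they explain most of the variance. We write $\mu$ for its limiting distribution of singular values. There are three main results.

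First, we give a single variance formula for a large class of estimators. Each is defined by a function $\psi$ applied to singular values, and its asymptotic variance depends on the outcomes only through $\mu$ (Theorem \ref{thm:var}). Boundedness of $\psi$ removes confounders of any strength. No weights, ranks or propensities need to be known.

Second, we find the efficiency bound. Let $1/I(\mu)$ be the infimum of these variances. In every Gaussian factor model it bounds the risk of \textit{all} estimators, including those that know the confounders and the distribution of the data (Theorem \ref{thm:bound}).

Third, the bound is attainable. One computes ridge Synthetic Controls at several penalties and averages them, with weights read off the observed singular values (Theorem \ref{thm:eff}). The gain from averaging can be unbounded. With as many equally strong factors as units, the efficient variance tends to zero with the noise level, while the variances of the best ridge and the best nuclear norm estimator do not (Proposition \ref{prop:ex}).

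We build on work on Synthetic Controls (Abadie et al., 2010; Ben-Michael et al., 2021; Arkhangelsky et al., 2021) and on factor models for causal panels (Bai, 2009; Athey et al., 2021; Bai and Wang, 2026). Armstrong et al. (2022) allow a bounded number of weak factors, and Yan and Wainwright (2024) prove instance optimality at low rank. Deaner et al. (2026) and Freeman and Kristensen (2026) allow smooth nonlinear factor structures. In these factor models the systematic part of the outcomes is of low rank or well approximated by a matrix of low rank. Athey et al. (2025) compare estimators by simulation and find that the ranking varies widely across designs. Capponi and Stojnic (2024) use free probability to compute the error of nuclear norm completion with a missing block, and Dobriban and Wager (2018) compute the risk of ridge regression in proportional dimensions. To our knowledge, no efficiency bound or efficient estimator was available when the rank is proportional to the size of the panel.

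Several ideas come from elsewhere. Our results parallel the classical theory of location estimation (Huber, 1964; Stone, 1975; Bickel, 1982). Moon and Weidner (2018) write the least squares and nuclear norm criteria as sums over singular values. Shen et al. (2023) show that vertical and horizontal ridge regressions coincide, also after double centering. Our slope functional is the limit of the divergence formula of Cand\`es et al. (2013). The quantity $I(\mu)$ is the free Fisher information of Voiculescu (1993), in a rectangular form (see Benaych-Georges, 2009). One step in our lower bound shows that spectral shrinkage is asymptotically Bayes optimal for denoising. That phenomenon is studied by Bun et al. (2016), Troiani et al. (2022) and Semerjian (2024); we give a direct proof based on convexity.

\section{Setup}

We observe $N$ units over $T$ periods, where $T\to\infty$, $N\le T$ and $N/T\to\gamma\in(0,1]$. The case $N>T$ follows by transposition. Let $D_i\in\{0,1\}$ mark the $N_1$ treated units and $S_t\in\{0,1\}$ the $T_1$ treated periods. As in Imbens and Viviano (2023), the effect is constant:
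$$
Y_{it}=Y_{it}(0)+\tau W_{it},\qquad W_{it}=D_iS_t .
$$
Vector norms are Euclidean and $\langle\cdot,\cdot\rangle$ is the Frobenius inner product. A random matrix $H$ is \textit{bi-invariant} if $O_1HO_2$ has the law of $H$ for all orthogonal $O_1,O_2$.

\subsection{Data generating process and confounding}

\begin{ass}[Outcomes]\label{a:out}
$Y_{it}(0)=\iota_i+\iota'_t+L_{it}+H_{it}$, where $\operatorname{rank}(L)=o_p(T)$. The empirical distribution of the $N$ singular values of $H/\sqrt T$ converges weakly, in probability, to a nonrandom probability measure $\mu$ without atoms.
\end{ass}

The fixed effects and the size of $L$ are unrestricted, and $H$ may have full rank.

\begin{ass}[Assignment]\label{a:assign}
Given $\cF=\sigma(Y(0),L,H,p,q)$, the $D_i$ and $S_t$ are independent Bernoulli variables with unknown probabilities $p_i$ and $q_t$. Put
$$
\bar N_1=\sum_ip_i,\quad \bar T_1=\sum_tq_t,\quad
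\Delta^2=\frac{\sum_i(p_i-\bar N_1/N)^2}{\bar N_1},\quad
\Delta'^2=\frac{\sum_t(q_t-\bar T_1/T)^2}{\bar T_1}.
$$
For a constant $\kappa$, $p_i\le\kappa\bar N_1/N$ and $q_t\le\kappa\bar T_1/T$. In probability, $\bar N_1,\bar T_1\to\infty$, $\bar N_1/N\to0$, $\bar T_1/T\to0$ and $\sqrt T\Delta\Delta'\to0$.
\end{ass}

Here $\Delta$ measures confounding in who is treated and $\Delta'$ confounding in when. Since $\Delta^2\le\kappa\bar N_1/N$ and $\Delta'^2\le\kappa\bar T_1/T$, the last condition holds whenever $\bar N_1\bar T_1=o(T)$. It also holds if either side is unconfounded.

Our estimators ignore the order of the periods. If periods are i.i.d.\ and $q_t$ depends on the period-$t$ factors, we may therefore sort the treated periods last. This gives the usual design, with a random adoption date at which the law of the factors changes. Appendix \ref{app:single} treats fixed assignments, including a single treated unit.

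\begin{ass}[High-dimensional component]\label{a:high}
At least one of the following holds.
\begin{itemize}
\item[(A)] The law of $H$ is invariant under permutations of its rows and of its columns, and $H$ is independent of $(p,q)$.
\item[(B)] $H$ is bi-invariant.
\end{itemize}
\end{ass}

\begin{exmp}[Random factors and loadings]\label{ex:factor}
Let $H_{it}=\Gamma_i^\top\Lambda_t+\varepsilon_{it}$, with mutually independent i.i.d.\ loadings, factors and shocks. The dimension of $\Gamma_i$ is arbitrary. Suppose selection depends only on $o(T)$ further, independent, endogenous loadings and factors, and collect all terms involving them in $L$. Then (A) holds, for any distributions. If $\Gamma_i,\Lambda_t,\varepsilon_{it}$ are centered Gaussian, with arbitrary covariance matrices, then (B) holds. In that case selection may depend on all loadings and all factors at once. \qed
\end{exmp}

These assumptions are not nested with those of Imbens and Viviano (2023). They leave one side of the panel unrestricted and impose exact matching on the other. We bound the relative propensities on both sides, and we drop their bound on the norms of the factors and loadings.

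\subsection{Research questions}

\begin{itemize}
\item[Q1] \textit{How do the estimators in use compare?} Section \ref{sec:compare} computes their variances.
\item[Q2] \textit{What is the best possible precision, and can it be reached?} Section \ref{sec:eff} gives the bound, an efficient estimator and confidence intervals.
\item[Q3] \textit{Does the choice of estimator matter?} Section \ref{sec:disc} shows when it does.
\end{itemize}

\section{Comparison of estimators}\label{sec:compare}

\subsection{A common form}

Let $\Psi$ be the set of odd, bounded, Lipschitz functions on $\mathbb R$. For a matrix with singular value decomposition $X=\sum_ks_k\ell_kr_k^\top$, write $\psi(X)=\sum_k\psi(s_k)\ell_kr_k^\top$. Let $C_N$ and $C_T$ be the centering matrices, and write $C_NWC_T=w\,uv^\top$ with
$$
u=\frac{C_ND}{\|C_ND\|},\qquad v=\frac{C_TS}{\|C_TS\|},\qquad w=\|C_ND\|\,\|C_TS\|.
$$
A \textit{spectral estimator} is a solution $\hat\tau$ of
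\begin{equation}\label{eq:M}
u^\top\psi\Big(C_N(Y-\hat\tau W)C_T/\sqrt T\Big)v=0 .
\end{equation}
This is the first-order condition for minimizing $\sum_k\int_0^{s_k}\psi$ over the singular values $s_k$ of the centered and scaled residual matrix. The leading methods take this form.

\begin{center}
\begin{tabular}{lll}
\hline
Estimator & $\psi(s)$ for $s\ge0$ & Analogue for location\\
\hline
Difference-in-Differences & $s$ & mean\\
Principal components & $s\,1\{s<c\}$ & skipped mean\\
Nuclear norm penalty & $\min(s,c)$ & Huber's estimator\\
Ridge Synthetic Control & $\psi_\eta(s)=s/(s^2+\eta^2)$ & Cauchy likelihood\\
\hline
\end{tabular}
\end{center}

The last two functions belong to $\Psi$. The first is unbounded, and the corresponding estimator is biased under confounding. Principal components are covered when the cutoff lies in a fixed interval that is free of singular values, since $\psi$ can be interpolated there. The next proposition explains the last row.

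\begin{prop}[Ridge Synthetic Control]\label{prop:ridge}
Write $C_NYC_T/\sqrt T$ in orthonormal bases with first vectors $u$ and $v$ as $\left(\begin{smallmatrix}m&x^\top\\ y&X_0\end{smallmatrix}\right)$. For $\psi=\psi_\eta$, Equation \eqref{eq:M} has the unique solution
$$
\hat\tau_\eta=\frac{\sqrt T}{w}\Big\{m-x^\top(X_0^\top X_0+\eta^2\mathrm{Id})^{-1}X_0^\top y\Big\}.
$$
\end{prop}
\begin{proof} See Appendix \ref{pf:ridge}. \end{proof}

The first term is Difference-in-Differences. With one treated unit and period, $\hat\tau_\eta$ is the ridge Synthetic Control with an intercept and weights summing to one. With a treated block, contrasts among treated units and among treated periods serve as additional controls.

\subsection{Asymptotic distribution}

Let $\mu_1$ be the symmetrization of $\mu$ on $\mathbb R$, and let $\mu_2=\gamma\mu_1+(1-\gamma)\delta_0$, with $\delta_0$ the point mass at zero. Define
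$$
\|\psi\|_\mu^2=\int\psi^2d\mu,\qquad
b(\psi)=\iint\frac{\psi(x)-\psi(y)}{x-y}\,d\mu_1(x)\,d\mu_2(y),\qquad
V(\psi)=\frac{\|\psi\|_\mu^2}{b(\psi)^2}.
$$

\begin{thm}[Variance of spectral estimators]\label{thm:var}
Let Assumptions \ref{a:out}--\ref{a:high} hold, and let $\psi\in\Psi$ have $b(\psi)\ne0$. With probability tending to one, \eqref{eq:M} has a solution with $w(\hat\tau-\tau)=o_p(\sqrt T)$. If $\psi$ is nondecreasing or $\psi=\psi_\eta$, every solution has this property. Any such solution satisfies
$$
\sqrt{N_1T_1}(\hat\tau-\tau)=\frac{Z(\psi)}{b(\psi)}+o_p(1),\qquad
Z(\psi)=\sqrt{\frac{T}{\bar N_1\bar T_1}}\sum_{i,t}(D_i-p_i)(S_t-q_t)M_{it},
$$
where $M=\psi(H/\sqrt T)$, $\E[Z(\psi)\mid\cF]=0$ and $\E[Z(\psi)^2\mid\cF]\to_p\|\psi\|_\mu^2$. If
\begin{equation}\label{eq:K}
\sum_{i,t}M_{it}^4=o_p(\bar N_1\bar T_1),
\end{equation}
then $\sqrt{N_1T_1}(\hat\tau-\tau)\to_d\cN(0,V(\psi))$. Condition \eqref{eq:K} always holds under (B).
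\end{thm}
\begin{proof} See Appendix \ref{pf:var}. \end{proof}

The confounders do not appear in the limit. Their contribution to \eqref{eq:M} is at most $\|\psi\|_\infty\Delta\Delta'$, however strong they are. This product has the doubly robust form of the bias in Imbens and Viviano (2023). Condition \eqref{eq:K} only requires the kurtosis of the entries of $M$ to be small relative to the number of treated cells.

\section{Efficiency}\label{sec:eff}

\subsection{The efficiency bound}

Define
\begin{equation}\label{eq:I}
I(\mu)=\sup_{\psi\in\Psi,\ \|\psi\|_\mu>0}\frac{b(\psi)^2}{\|\psi\|_\mu^2}
=\sup_{\psi\in\Psi}\Big\{2b(\psi)-\|\psi\|_\mu^2\Big\}.
\end{equation}
By construction, no estimator in Theorem \ref{thm:var} improves on $1/I(\mu)$. Our main result is that, in Gaussian factor models, no other estimator does either.

\begin{thm}[Efficiency bound]\label{thm:bound}
Let Assumption \ref{a:out} hold with $H=A+\varepsilon$. Here $\varepsilon$ has i.i.d.\ $\cN(0,\sigma^2)$ entries, $\sigma>0$, and $A$ is bi-invariant and independent of $\varepsilon$. Let $W\neq0$, $L$ and the fixed effects be nonrandom. Then $0<I(\mu)\le\sigma^{-2}$. For every $\tau_0$ and $h$, the log likelihood ratio of $\tau_0+h/\sqrt{N_1T_1}$ against $\tau_0$ equals, under $\tau_0$,
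$$
hZ^\star-\tfrac12h^2I(\mu)+o_p(1),\qquad Z^\star\to_d\cN(0,I(\mu)).
$$
Hence, for every continuous nondecreasing loss $l\ge0$ and every estimator $\hat\tau$, even one that uses $L$, the fixed effects and the law of $H$,
$$
\lim_{c\to\infty}\liminf_{T\to\infty}\sup_{|\tau-\tau_0|\le c/\sqrt{N_1T_1}}
\E_\tau\, l\Big(\sqrt{N_1T_1}\,|\hat\tau-\tau|\Big)\ \ge\ \E\, l\Big(\big|\cN(0,1/I(\mu))\big|\Big).
$$
\end{thm}
\begin{proof} See Appendix \ref{pf:bound}. \end{proof}

The theorem covers the Gaussian model of Example \ref{ex:factor}, whatever the number and strength of the factors. It applies conditionally when $W$, $L$ and the fixed effects are random and independent of $H$. The likelihood is an integral over all factors and loadings, and we do not compute it. The proof uses only that the posterior mean of $A$ is the gradient of a convex function. This forces the score to vary regularly with the singular values.

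\subsection{An efficient estimator and confidence intervals}

Fix distinct penalties $\eta_1,\eta_2,\dots>0$ with an accumulation point in $(0,\infty)$. Let $\hat\mu$ be the empirical distribution of the singular values of $C_NYC_T/\sqrt T$. For $j,k\le J$ compute
$$
\hat m_j=\int\frac{d\hat\mu(s)}{s^2+\eta_j^2},\qquad
\hat b_j=\hat m_j\Big(\frac NT\eta_j^2\hat m_j+1-\frac NT\Big),\qquad
\hat\Sigma_{jk}=\int\psi_{\eta_j}\psi_{\eta_k}\,d\hat\mu ,
$$
and set
$$
\hat I_J=\hat b^\top\hat\Sigma^{-1}\hat b,\qquad
\hat\tau^{(J)}=\frac1{\hat I_J}\sum_{j\le J}(\hat\Sigma^{-1}\hat b)_j\,\hat b_j\,\hat\tau_{\eta_j}.
$$
This is the generalized least squares average of $J$ ridge Synthetic Controls. Its weights sum to one.

\begin{thm}[Attaining the bound]\label{thm:eff}
Let Assumptions \ref{a:out}--\ref{a:high} hold. Suppose that \eqref{eq:K} holds for each $\psi_{\eta_j}$, as it does under (B). For each fixed $J$, $\hat I_J\to_pI_J$ for a constant $I_J>0$, and
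$$
\sqrt{N_1T_1}\,(\hat\tau^{(J)}-\tau)\to_d\cN(0,1/I_J).
$$
If $I(\mu)<\infty$, then $I_J\uparrow I(\mu)$. Consequently, if $J\to\infty$ slowly enough, $\hat I_J\to_pI(\mu)$ and the limit is $\cN(0,1/I(\mu))$. In both cases $\hat\tau^{(J)}\pm z_{1-\alpha/2}(N_1T_1\hat I_J)^{-1/2}$ has asymptotic coverage $1-\alpha$.
\end{thm}
\begin{proof} See Appendix \ref{pf:eff}. \end{proof}

The law of $\hat\tau^{(J)}-\tau$ does not depend on $\tau$, so the estimator attains the bound of Theorem \ref{thm:bound} for bounded losses. Ignorance of the confounders, the propensities and the factor structure has no first-order cost. The same variance is obtained in non-Gaussian models with the same spectrum.

\section{Synthetic Controls or factor models: a discussion}\label{sec:disc}

When $I(\mu)<\infty$, the Riesz representation theorem turns \eqref{eq:I} into a ranking of all spectral estimators.

\begin{cor}[Relative efficiency]\label{cor:rel}
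If $I(\mu)<\infty$, there is a unique $\psi^\star\in L^2(\mu)$ with $b(\psi)=\int\psi\psi^\star d\mu$ for all $\psi\in\Psi$. The efficiency $1/\{I(\mu)V(\psi)\}$ is the squared cosine of the angle between $\psi$ and $\psi^\star$. In particular, $\psi$ is efficient if and only if it is proportional to $\psi^\star$ almost everywhere.
\end{cor}

\begin{rem}[Explicit form]
For $\mu$ with a sufficiently regular density,
$$
\psi^\star(s)=2\gamma\,\mathrm{p.v.}\!\int\frac{d\mu_1(x)}{s-x}+\frac{1-\gamma}{s}.
$$
If $\gamma=1$ and $\mu_1$ has density $\rho\in L^3$, then $I(\mu)=\frac{4\pi^2}{3}\int\rho^3$ (Voiculescu, 1993). We do not use these formulas in the proofs. \qed
\end{rem}

Letting $c\to\infty$ in $\psi(s)=\min(s,c)$ shows that $1/I(\mu)\le\int s^2d\mu$. The right side is the variance of principal components with a cutoff above the support of $\mu$. That estimator removes the strong factors and treats the others as noise.

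Suppose first that the factors and loadings have bounded norms, as in Imbens and Viviano (2023), and that the shocks are i.i.d.\ with variance $\sigma^2$. The factor matrix then has nuclear norm $O(T)$, so only $o(T)$ of its singular values are of order $\sqrt T$ or more. Thus $\mu$ is the spectrum of pure noise, and $1/I(\mu)=\sigma^2$. The terms due to factors and loadings in their variance formulas can be removed entirely. With more weak factors the estimators separate.

\begin{prop}[Unbounded inefficiency]\label{prop:ex}
Let $N=T$ and $H=\Gamma\Lambda^\top/\sqrt N+\varepsilon$. Here $\Gamma,\Lambda$ are $N\times N$ with i.i.d.\ $\cN(0,1)$ entries, $\varepsilon$ has i.i.d.\ $\cN(0,\sigma^2)$ entries, the three are independent, and $0<\sigma\le1/4$. Then:
\begin{itemize}
\item[(i)] every ridge Synthetic Control has $V\ge1/3$;
\item[(ii)] every nuclear norm estimator has $V\ge1/1352$;
\item[(iii)] principal components with a cutoff above the support of $\mu$ have $V=1+\sigma^2$;
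\item[(iv)] $1/I(\mu)\le11/\lfloor\frac12\log_2(1/\sigma)\rfloor$, which tends to zero as $\sigma\to0$.
\end{itemize}
\end{prop}
\begin{proof} See Appendix \ref{pf:ex}. \end{proof}

In this model each scale of singular values carries a comparable amount of information about $\tau$. One penalty uses one scale, and the average in Theorem \ref{thm:eff} uses all of them. The gain grows only logarithmically here, and we have not optimized the constants.

\section{Conclusion}

In large panels with many factors, the precision of spectral estimators of a treatment effect is governed by the singular value distribution of the outcomes. Its free Fisher information gives the efficiency bound in Gaussian factor models, and an average of ridge Synthetic Controls reaches that bound despite confounding.

Some questions remain. The variance formula is nonparametric, but the lower bound over all estimators is proved only for Gaussian noise and bi-invariant signals; other structure may allow further gains. Our intervals are valid for every fixed $J$, but we give no data-driven rule for letting $J$ grow. Simplex-constrained weights and hard thresholding inside the spectrum fall outside Theorem \ref{thm:var}. Serial dependence, heterogeneous effects and staggered adoption are natural next steps.

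\section*{References}
{\small\setlength{\parindent}{0pt}\setlength{\parskip}{2pt}

Abadie, A., A. Diamond and J. Hainmueller (2010). Synthetic control methods for comparative case studies. \textit{JASA} 105.

Alexeev, N., F. G\"otze and A. Tikhomirov (2010). On the asymptotic distribution of singular values of products of large rectangular random matrices. Preprint.

Arkhangelsky, D., S. Athey, D. Hirshberg, G. Imbens and S. Wager (2021). Synthetic difference-in-differences. \textit{American Economic Review} 111.

Armstrong, T., M. Weidner and A. Zeleneev (2022). Robust estimation and inference in panels with interactive fixed effects. Preprint.

Athey, S., M. Bayati, N. Doudchenko, G. Imbens and K. Khosravi (2021). Matrix completion methods for causal panel data models. \textit{JASA} 116.

Athey, S., G. Imbens, Z. Qu and D. Viviano (2025). Triply robust panel estimators. arXiv:2508.21536.

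Bai, J. (2009). Panel data models with interactive fixed effects. \textit{Econometrica} 77.

Bai, J. and P. Wang (2026). Causal inference using factor models. arXiv:2606.29691.

Bellec, P. and C.-H. Zhang (2021). Second-order Stein: SURE for SURE and other applications in high-dimensional inference. \textit{Annals of Statistics} 49.

Ben-Michael, E., A. Feller and J. Rothstein (2021). The augmented synthetic control method. \textit{JASA} 116.

Benaych-Georges, F. (2009). Rectangular random matrices, entropy, and Fisher's information. \textit{Journal of Operator Theory} 62.

Biane, P. (1997). On the free convolution with a semi-circular distribution. \textit{Indiana University Mathematics Journal} 46.

Bickel, P. (1982). On adaptive estimation. \textit{Annals of Statistics} 10.

Bun, J., R. Allez, J.-P. Bouchaud and M. Potters (2016). Rotational invariant estimator for general noisy matrices. \textit{IEEE Transactions on Information Theory} 62.

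Cand\`es, E., C. Sing-Long and J. Trzasko (2013). Unbiased risk estimates for singular value thresholding and spectral estimators. \textit{IEEE Transactions on Signal Processing} 61.

Capponi, A. and M. Stojnic (2024). Exact error in matrix completion: approximately low-rank structures and missing blocks. arXiv:2401.00578.

Deaner, B., C.-W. Hsiang and A. Zeleneev (2026). Simple specification-free causal inference in large panels. arXiv:2503.20769.

Dobriban, E. and S. Wager (2018). High-dimensional asymptotics of prediction: ridge regression and classification. \textit{Annals of Statistics} 46.

Dozier, R. B. and J. Silverstein (2007). On the empirical distribution of eigenvalues of large dimensional information-plus-noise-type matrices. \textit{Journal of Multivariate Analysis} 98.

Freeman, H. and D. Kristensen (2026). Inference on linear regressions with two-way unobserved heterogeneity. arXiv:2605.06491.

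Huber, P. (1964). Robust estimation of a location parameter. \textit{Annals of Mathematical Statistics} 35.

Imbens, G. and D. Viviano (2023). Identification and inference for synthetic controls with confounding. arXiv:2312.00955.

Lewis, A. (1995). The convex analysis of unitarily invariant matrix functions. \textit{Journal of Convex Analysis} 2.

Moon, H. R. and M. Weidner (2018). Nuclear norm regularized estimation of panel regression models. Preprint.

Semerjian, G. (2024). Matrix denoising: Bayes-optimal estimators via low-degree polynomials. \textit{Journal of Statistical Physics} 191.

Shen, D., P. Ding, J. Sekhon and B. Yu (2023). Same root different leaves: time series and cross-sectional methods in panel data. \textit{Econometrica} 91.

Stone, C. (1975). Adaptive maximum likelihood estimators of a location parameter. \textit{Annals of Statistics} 3.

Troiani, E., V. Erba, F. Krzakala, A. Maillard and L. Zdeborov\'a (2022). Optimal denoising of rotationally invariant rectangular matrices. \textit{Mathematical and Scientific Machine Learning}.

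van der Vaart, A. and J. Wellner (1996). \textit{Weak Convergence and Empirical Processes}. Springer.

Voiculescu, D. (1993). The analogues of entropy and of Fisher's information measure in free probability theory, I. \textit{Communications in Mathematical Physics} 155.

Yan, Y. and M. Wainwright (2024). Entrywise inference for missing panel data: a simple and instance-optimal approach. arXiv:2401.13665.
\par}

\appendix

\section{Inference with a single treated unit}\label{app:single}

When $H$ is bi-invariant, the assignment can be fixed and the number of treated cells need not grow.

\begin{prop}[Fixed assignment]\label{prop:single}
Let Assumption \ref{a:out} hold with $H$ bi-invariant and $W,L$ nonrandom. Let $1\le N_1=o(N)$ and $1\le T_1=o(T)$. Let $\lambda$ be the norm of the projection of $u$ on the column space of $C_NL$, and $\lambda'$ that of $v$ on the row space of $LC_T$. If $\lambda,\lambda'\to0$ and $\sqrt T\lambda\lambda'\to0$, then the normal limit in Theorem \ref{thm:var} and all conclusions of Theorem \ref{thm:eff} hold.
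\end{prop}
\begin{proof} See Appendix \ref{pf:single}. \end{proof}

For example, let $L$ have rank $k$, and let the treated units and periods have leverage $O(k/T)$ in these two spaces. Then $k^2N_1T_1=o(T)$ suffices.

\section{Proofs}

Write $X_H=H/\sqrt T$ and $\tilde X=C_NY(0)C_T/\sqrt T$. For an $N\times T$ matrix $X$, let $X^\sharp=\left(\begin{smallmatrix}0&X\\X^\top&0\end{smallmatrix}\right)$. If $f$ has even part $f_e$ and odd part $f_o$, then
$$
f(X^\sharp)=\begin{pmatrix}f_e(\sqrt{XX^\top})&f_o(X)\\ f_o(X)^\top&f_e(\sqrt{X^\top X})\end{pmatrix}.
$$
Let $u_\sharp=(u,0)$ and $v_\sharp=(0,v)$. We call $(X,u,v)$ \textit{isotropic} if $u,v$ are unit vectors and, for every bounded continuous $f$,
$$
u_\sharp^\top f(X^\sharp)u_\sharp\to_p\int f\,d\mu_1,\qquad
v_\sharp^\top f(X^\sharp)v_\sharp\to_p\int f\,d\mu_2,\qquad
u_\sharp^\top f(X^\sharp)v_\sharp\to_p0 .
$$

\subsection{Auxiliary lemmas}

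\begin{lem}[Low-rank perturbations]\label{l:rank}
Under Assumption \ref{a:out}, the singular value distributions of $\tilde X$ and of $C_NYC_T/\sqrt T$ converge to $\mu$ in probability. For bounded continuous $f$, $\|f(\tilde X^\sharp)-f(X_H^\sharp)\|_F=o_p(\sqrt T)$.
\end{lem}
\begin{proof}
Both matrices differ from $X_H$ by a matrix of rank at most $\operatorname{rank}(L)+3$, so the first claim follows by interlacing. For $f(x)=(x-z)^{-1}$ with $z\notin\mathbb R$, the resolvent identity shows that the difference has rank $o_p(T)$ and operator norm at most $2/|\operatorname{Im}z|$. Linear combinations of such functions are uniformly dense among continuous functions vanishing at infinity. For general $f$, multiply by a continuous cutoff. By tightness of the two spectral distributions, this changes both matrices by an arbitrarily small multiple of $\sqrt T$ in Frobenius norm, with probability tending to one.
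\end{proof}

\begin{lem}[Linearization]\label{l:lin}
Let $\psi\in\Psi$. The map $X\mapsto\psi(X)$ is $\Lip(\psi)$-Lipschitz in Frobenius norm. If $\psi$ is nondecreasing, so is $F(\theta)=u^\top\psi(X+\theta uv^\top)v$. If $(X,u,v)$ is isotropic and $\theta_T\to0$, then
$$
\sup_{0<|\theta|\le\theta_T}\Big|\frac{F(\theta)-F(0)}{\theta}-b(\psi)\Big|\to_p0 .
$$
\end{lem}
\begin{proof}
Let $f^{[1]}(x,y)=(f(x)-f(y))/(x-y)$, set to zero when $x=y$. For symmetric matrices $B',B$ with orthonormal eigenpairs $(x_k,\alpha_k)$ and $(y_l,\beta_l)$,
$$
\alpha_k^\top\{f(B')-f(B)\}\beta_l=f^{[1]}(x_k,y_l)\,\alpha_k^\top(B'-B)\beta_l .
$$
Hence $\|f(B')-f(B)\|_F\le\Lip(f)\|B'-B\|_F$, which gives the first claim.

Take $B=X^\sharp$, $e=(uv^\top)^\sharp$ and $B'=B+\theta e$. The same identity gives
$$
2\{F(\theta)-F(0)\}=\tr\big[e\{\psi(B')-\psi(B)\}\big]=\theta\int\psi^{[1]}d\nu_\theta ,
$$
where $\nu_\theta$ puts mass $(\alpha_k^\top e\beta_l)^2$ at $(x_k,y_l)$. This is a positive measure of total mass $\|e\|_F^2=2$. Since $X$ is arbitrary, the second claim follows.

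For Lipschitz $f,g$ with compact support,
$$
\int f(x)g(y)\,d\nu_\theta=\tr[ef(B')eg(B)]=\tr[ef(B)eg(B)]+O(|\theta|).
$$
Abbreviating $f(B),g(B)$ to $f,g$, the last trace is
$$
(v_\sharp^\top fv_\sharp)(u_\sharp^\top gu_\sharp)+(u_\sharp^\top fu_\sharp)(v_\sharp^\top gv_\sharp)+2(u_\sharp^\top fv_\sharp)(u_\sharp^\top gv_\sharp).
$$
Any subsequence has a further subsequence along which the isotropy limits hold almost surely for a countable dense family of such functions. Along it, almost surely and for every sequence $\theta\to0$, $\nu_\theta$ converges vaguely to $\mu_2\otimes\mu_1+\mu_1\otimes\mu_2$. The limit has mass $2$, so the convergence is weak. The limit gives no mass to the diagonal, because $\mu_1$ has no atoms. The function $\psi^{[1]}$ is bounded, symmetric and continuous off the diagonal. Hence $\int\psi^{[1]}d\nu_\theta\to2b(\psi)$.
\end{proof}

\begin{lem}[Invariant matrices]\label{l:haar}
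Let $N'/N\to1$ and $T'/T\to1$.
\begin{itemize}
\item[(i)] Let $M$ be a bi-invariant $N'\times T'$ matrix with $\|M\|_\op\le C$ and $\|M\|_F^2/N\to_pc$. Then the four variables $\sqrt TM_{it}$, $i,t\le2$, have bounded moments of every order and converge jointly to independent $\cN(0,c)$ variables.
\item[(ii)] Let $B$ be a symmetric $d\times d$ matrix with $\|B\|_\op\le C$, whose law is invariant under orthogonal conjugation. Then $\E(o^\top Bo-\tr B/d)^2\le2C^2/d$ for every fixed unit vector $o$.
\end{itemize}
In particular, if $H$ is bi-invariant and $u,v$ are fixed unit vectors, then $(X_H,u,v)$ is isotropic and $\sqrt Tu^\top\psi(X_H)v\to_d\cN(0,\|\psi\|_\mu^2)$ for $\psi\in\Psi$.
\end{lem}
\begin{proof}
We may replace $M_{it}$ by $o_i^\top Mo'_t$, where $(o_1,o_2)$ and $(o'_1,o'_2)$ come from independent standard Gaussian vectors $g_i,g'_t$ by Gram--Schmidt. The moment bound holds because $\E|o_1^\top x|^m\le C_m\|x\|^mN'^{-m/2}$. The Gram--Schmidt coefficients of $g_i/\sqrt N$ and $g'_t/\sqrt T$ converge to those of the identity, so $\sqrt To_i^\top Mo'_t=g_i^\top Mg'_t/\sqrt N+o_p(1)$. Given $(M,g')$, these variables are Gaussian and independent across $i$. Their covariances are $g_t'^\top M^\top Mg'_{t'}/N\to_pc\,1\{t=t'\}$. Part (ii) is the variance bound for a quadratic form in a uniform unit vector.
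\end{proof}

\subsection{Proof of Proposition \ref{prop:ridge}}\label{pf:ridge}

Subtracting $\hat\tau W$ changes only the corner entry, to $m'=m-\hat\tau w/\sqrt T$. Call the resulting matrix $X$. The left side of \eqref{eq:M} is the corner entry of $X(X^\top X+\eta^2\mathrm{Id})^{-1}$. By block inversion, the first column of this inverse is a positive multiple of $(1,-\beta)$, where $\beta$ is the ridge coefficient of the first column of $X$ on the others. So \eqref{eq:M} says that the residual $m'-x^\top\beta$ is zero. By the Sherman--Morrison formula,
$$
m'-x^\top\beta=\frac{m'-x^\top(X_0^\top X_0+\eta^2\mathrm{Id})^{-1}X_0^\top y}{1+x^\top(X_0^\top X_0+\eta^2\mathrm{Id})^{-1}x}.
$$
\qed

\subsection{Proof of Theorem \ref{thm:var}}\label{pf:var}

Put $\xi=(D-p)/\sqrt{\bar N_1}$, $\xi'=(S-q)/\sqrt{\bar T_1}$, $a_i=p_i/\bar N_1$ and $a'_t=q_t/\bar T_1$. The weights $a_i\le\kappa/N$ and $a'_t\le\kappa/T$ each sum to one. Given $\cF$, the coordinates of $\xi$ and $\xi'$ are independent and centered. Moreover $\E\xi_i^2=a_i(1-p_i)$, $\E\xi_i^4\le a_i/\bar N_1$ and $\max_ip_i\to_p0$, and likewise for $\xi'$. For $\cF$-measurable $Q$, $x$ and symmetric $B$, it follows that, given $\cF$,
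\begin{gather}
\E(\xi^\top Q\xi')^2\le\frac{\kappa^2\|Q\|_F^2}{NT},\qquad
\E(x^\top Q\xi')^2\le\frac{\kappa\|Q\|_\op^2\|x\|^2}{T},\label{eq:bil}\\
\operatorname{Var}(\xi^\top B\xi)\le\|B\|_\op^2\Big(\frac{2\kappa^2}{N}+\frac1{\bar N_1}\Big).\label{eq:quad}
\end{gather}
The same bounds hold with units and periods exchanged.

\paragraph{The propensities do not affect second moments.}
Let $B=f_e(\sqrt{X_HX_H^\top})$ and $M=\psi(X_H)$, with $f$ bounded and continuous. We claim that
\begin{equation}\label{eq:bal}
\sum_ia_iB_{ii}-\frac{\tr B}{N}\to_p0,\qquad T\sum_{i,t}a_ia'_tM_{it}^2\to_p\|\psi\|_\mu^2 ,
\end{equation}
and that the first limit also holds for periods.

Under (A), we may apply independent uniform permutations to the rows and columns of $H$. If $|z_i|\le K$ and $\pi$ is a uniform permutation, $\sum_ia_iz_{\pi(i)}$ has mean $\sum_iz_i/N$ and variance at most $\kappa K^2/(N-1)$. This gives the first limit. For the second, apply the same bound to the rows, with $z_i=T\sum_ta'_tM_{it}^2\le\kappa\|\psi\|_\infty^2$. Then apply it to the columns, with $z_t=(T/N)\sum_iM_{it}^2\le(T/N)\|\psi\|_\infty^2$. The sum is therefore $\|M\|_F^2/N+o_p(1)$.

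Under (B), Lemma \ref{l:haar}(ii) gives $N^{-1}\sum_i|B_{ii}-\tr B/N|\to_p0$. This implies the first limit for any weights bounded by $\kappa/N$. For the second, let $R_{it}=TM_{it}^2-\|\psi\|_\mu^2$. Then $|\sum_{i,t}a_ia'_tR_{it}|\le\kappa\|R\|_\op/\sqrt{NT}$, and Lemma \ref{l:haar}(i) gives
$$
\frac{\E\|R\|_\op^4}{N^2T^2}\le\frac{\E\tr[(RR^\top)^2]}{N^2T^2}
=\E[R_{11}R_{12}R_{22}R_{21}]+O(1/N)\to0 .
$$
The same lemma gives $\E\sum_{i,t}M_{it}^4=O(1)$, so \eqref{eq:K} holds under (B).

\paragraph{The estimating equation at the true effect.}
We have $N_1/\bar N_1\to_p1$ and $\|C_ND\|^2=N_1(1-N_1/N)$. Hence $u=(1+o_p(1))(C_N\xi+\bar u)$ with a scalar prefactor, where $\bar u=C_Np/\sqrt{\bar N_1}$ has norm $\Delta\to_p0$. Similarly $v=(1+o_p(1))(C_T\xi'+\bar v)$ with $\|\bar v\|=\Delta'$, and $w/\sqrt{N_1T_1}\to_p1$.

The matrix $\tilde M=\psi(\tilde X)$ is doubly centered and $\|\tilde M\|_\op\le\|\psi\|_\infty$. Therefore
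$$
u^\top\tilde Mv=(1+o_p(1))\big\{\xi^\top\tilde M\xi'+\bar u^\top\tilde M\xi'+\xi^\top\tilde M\bar v+\bar u^\top\tilde M\bar v\big\}.
$$
The last term is at most $\|\psi\|_\infty\Delta\Delta'=o_p(T^{-1/2})$. The middle terms are $o_p(T^{-1/2})$ by \eqref{eq:bil}. By \eqref{eq:bil} and Lemma \ref{l:rank}, replacing $\tilde M$ by $M$ in the first term costs $o_p(T^{-1/2})$. Thus
\begin{equation}\label{eq:score}
\sqrt Tu^\top\psi(\tilde X)v=\sqrt T\xi^\top M\xi'+o_p(1)=Z(\psi)+o_p(1).
\end{equation}
The stated conditional moments of $Z(\psi)$ follow from \eqref{eq:bal}. This step used only that $\psi$ is odd, bounded and continuous.

\paragraph{Isotropy.}
The previous step gives $u_\sharp^\top f(\tilde X^\sharp)v_\sharp\to_p0$. Let $\tilde B=f_e(\sqrt{\tilde X\tilde X^\top})$. Since $\|u-\xi\|\to_p0$, \eqref{eq:quad} yields $u^\top\tilde Bu=\sum_ia_i\tilde B_{ii}+o_p(1)$. By Lemma \ref{l:rank},
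$$
\sum_ia_i|\tilde B_{ii}-B_{ii}|\le\kappa\|\tilde B-B\|_F/\sqrt N\to_p0 .
$$
By \eqref{eq:bal}, $u^\top\tilde Bu\to_p\int f\,d\mu_1$. The argument for $v$ is the same. The $T-N$ additional zero eigenvalues give the limit $\int f\,d\mu_2$. So $(\tilde X,u,v)$ is isotropic.

\paragraph{Expansion.}
With $\hat\theta=w(\tau-\hat\tau)/\sqrt T$, Equation \eqref{eq:M} reads $F(\hat\theta)=0$, where $F(\theta)=u^\top\psi(\tilde X+\theta uv^\top)v$. We have $F(0)=O_p(T^{-1/2})$. By Lemma \ref{l:lin}, the values $F(\pm T^{-1/4})$ have opposite signs with probability tending to one, so there is a root between these two points. If $\psi$ is nondecreasing, $F$ is monotone and all roots lie there. If $\psi=\psi_\eta$, the root is unique. For any root with $\hat\theta=o_p(1)$, Lemma \ref{l:lin} gives $0=F(0)+\hat\theta\{b(\psi)+o_p(1)\}$. The expansion follows from \eqref{eq:score}.

\paragraph{Asymptotic normality.}
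Given $(\cF,\xi')$, $Z(\psi)=\sum_i\xi_iz_i$ is a sum of independent terms, where $z=\sqrt TM\xi'$. Its variance is $\xi'^\top B'\xi'$, with $B'=TM^\top\operatorname{diag}(a_i(1-p_i))M$. This matrix has bounded operator norm. By \eqref{eq:quad} and \eqref{eq:bal}, the variance converges in probability to $\|\psi\|_\mu^2>0$. Moreover,
$$
\E[z_i^4\mid\cF]\le3\kappa^2\|\psi\|_\infty^4+\frac{\kappa T}{\bar T_1}\sum_tM_{it}^4 .
$$
The Lyapunov sum is at most $\kappa\sum_iz_i^4/(N\bar N_1)$. Its expectation given $\cF$ is therefore at most a constant times $1/\bar N_1+\sum_{i,t}M_{it}^4/(\bar N_1\bar T_1)$. This tends to zero under \eqref{eq:K}. \qed

\subsection{Proof of Theorem \ref{thm:bound}}\label{pf:bound}

Write $X=X_H$, and let $\pi$ be its density, which is smooth and positive. Define the normalized score
$$
G(X)=-\frac1T\nabla\log\pi(X)=\frac{\E[\varepsilon\mid X]}{\sigma^2\sqrt T},\qquad I_T=\frac{\E\|G(X)\|_F^2}{N}.
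$$
Jensen's inequality gives $I_T\le\sigma^{-2}$. The main task is to show that $I_T\to I(\mu)$.

\paragraph{Stein's identity.}
We claim that, for $\psi\in\Psi$,
\begin{equation}\label{eq:stein}
\frac{\langle\psi(X),\varepsilon\rangle}{\sigma^2N\sqrt T}\to b(\psi)\quad\text{in }L^2 .
\end{equation}
For a standard Gaussian vector $g$ and a Lipschitz vector field $\Phi$, the second-order Stein formula (Bellec and Zhang, 2021) implies
$$
\E\{\langle\Phi(g),g\rangle-\operatorname{div}\Phi(g)\}^2\le\E\|\Phi(g)\|^2+\E\|\nabla\Phi(g)\|_F^2 .
$$
Apply this given $A$, with $g=\varepsilon/\sigma$ and $\Phi(g)=\psi((A+\sigma g)/\sqrt T)$. By Lemma \ref{l:lin}, the right side is at most $N\|\psi\|_\infty^2+N\sigma^2\Lip(\psi)^2$. So the left side of \eqref{eq:stein} differs by $o(1)$ in $L^2$ from
$$
\frac1{NT}\sum_{i,t}\frac{\partial\psi(X)_{it}}{\partial X_{it}} .
$$
The summands exist almost surely, are identically distributed, and are bounded by $\Lip(\psi)$. Each converges to $b(\psi)$ in probability, by Lemmas \ref{l:lin} and \ref{l:haar} applied to coordinate vectors. This proves \eqref{eq:stein}.

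Taking expectations, $\E\langle\psi(X),G\rangle/N\to b(\psi)$. Hence
\begin{equation}\label{eq:gap}
\frac{\E\|G-\psi(X)\|_F^2}{N}=I_T-2b(\psi)+\|\psi\|_\mu^2+o(1).
\end{equation}
The left side is nonnegative, so $I(\mu)\le\liminf I_T\le\sigma^{-2}$. Also $I(\mu)>0$, because $b(\arctan)>0$.

\paragraph{Structure of the score.}
Up to a constant, $\log\pi(X)=\phi(X)-T\|X\|_F^2/(2\sigma^2)$, where
$$
\phi(x)=\log\E_A\exp\Big\{\frac{\sqrt T\langle x,A\rangle-\|A\|_F^2/2}{\sigma^2}\Big\}.
$$
The function $\phi$ is finite, smooth, convex, and invariant under left and right rotations. The gradient of such a function at $X=\sum_ks_k\ell_kr_k^\top$ is $\sum_k\partial_k\varphi(s)\,\ell_kr_k^\top$, where $\varphi$ is the restriction of $\phi$ to diagonal matrices (Lewis, 1995). Since $\varphi$ is convex and symmetric, comparing its gradients at $s$ and at $s$ with two coordinates swapped gives
$$
(s_k-s_l)\{\partial_k\varphi(s)-\partial_l\varphi(s)\}\ge0 .
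$$
Now $X-\sigma^2G=\sigma^2\nabla\phi/T$. It follows that
\begin{equation}\label{eq:mono}
G=\sum_kz_k\ell_kr_k^\top,\qquad\text{where } s_k-\sigma^2z_k\text{ is nondecreasing in }s_k .
\end{equation}

The coefficients are also bounded. We have $\E\|\varepsilon\|_\op\le2\sigma\sqrt T$. By Gaussian concentration and Jensen's inequality, $\E(\|G\|_\op-2/\sigma)_+^2\to0$. Let $K=3/\sigma$ and $\mathcal E=\{\max_k|z_k|\le K\}$. Then $\E[\|G\|_\op^2 1_{\mathcal E^c}]\to0$.

\paragraph{Approximating the score.}
Fix $\delta>0$, and choose $R$ with $\mu([R,\infty))<\delta$. Because $\mu$ has no atoms, we can split $[0,R)$ into finitely many intervals $U_j$ with
$$
\mu(U_j)\le\frac{\delta}{2R/\sigma^2+2K}.
$$
We can also choose $\chi_j\in\Psi$ with $0\le\chi_j\le1_{U_j}$ on $[0,\infty)$ and $\sum_j\int(1_{U_j}-\chi_j)\,d\mu<\delta$.

On $\mathcal E$, let $c_j$ be the coefficient $z_k$ of the smallest singular value in $U_j$. Put $c_j=0$ if there is none, or if $\mathcal E$ fails. The $c_j$ are functions of $X$, bounded by $K$. Let $\psi_c=\sum_jc_j\chi_j$.

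By \eqref{eq:mono}, on $\mathcal E$ the oscillations of $z_k$ within the intervals $U_j$ sum to at most $2R/\sigma^2+2K$. Also $|z_k-\psi_c(s_k)|\le2K$. Bound the squared error by $2K$ times the absolute error, and use the convergence of the singular value distribution. This gives
$$
\limsup_T\frac{\E\|G-\psi_c(X)\|_F^2}{N}\le2K(\delta+K\delta+K\delta).
$$

Since $c$ is a function of $X$, $\E\langle\psi_c(X),G\rangle=\E\langle\psi_c(X),\varepsilon\rangle/(\sigma^2\sqrt T)$. Apply \eqref{eq:stein} to each of the finitely many $\chi_j$. We obtain
\begin{align*}
I_T&=\frac1N\E\big[2\langle\psi_c(X),G\rangle-\|\psi_c(X)\|_F^2+\|G-\psi_c(X)\|_F^2\big]\\
&\le\E\big[2b(\psi_c)-\|\psi_c\|_\mu^2\big]+2K(1+2K)\delta+o(1)\\
&\le I(\mu)+2K(1+2K)\delta+o(1).
\end{align*}
As $\delta$ is arbitrary, $I_T\to I(\mu)$.

\paragraph{Local asymptotic normality.}
In this step let $u=D/\sqrt{N_1}$ and $v=S/\sqrt{T_1}$. Subtract the known terms and $\tau_0W$ from $Y$, and divide by $\sqrt T$. Under $\tau_0+h/\sqrt{N_1T_1}$ the data become $X+huv^\top/\sqrt T$. Under $\tau_0$, the log likelihood ratio is
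$$
\int_0^h\sqrt T\,u^\top G(X_r)v\,dr,\qquad X_r=X-ruv^\top/\sqrt T .
$$
Given $\delta\in(0,I(\mu))$, choose $\psi\in\Psi$ and rescale it so that $b(\psi)=\|\psi\|_\mu^2=:I'\ge I(\mu)-\delta$. Let $e(X)=\sqrt Tu^\top\{G(X)-\psi(X)\}v$. By bi-invariance and \eqref{eq:gap},
$$
\E e(X)^2=\frac{\E\|G-\psi(X)\|_F^2}{N}\to I(\mu)-I'\le\delta .
$$
Given $A$, the matrix $X_r$ is a Gaussian shift of $X$. By Jensen's inequality, the likelihood ratio of the law of $X_r$ to that of $X$ has second moment at most $\exp(r^2/\sigma^2)$. The Cauchy--Schwarz inequality then gives
$$
\limsup_T\E\Big|\int_0^he(X_r)\,dr\Big|\le|h|\,e^{h^2/(2\sigma^2)}\sqrt\delta .
$$
By Lemmas \ref{l:lin} and \ref{l:haar},
$$
\int_0^h\sqrt Tu^\top\psi(X_r)v\,dr=h\sqrt Tu^\top\psi(X)v-\tfrac12h^2I'+o_p(1),
$$
and $\sqrt Tu^\top\psi(X)v\to_d\cN(0,I')$. Letting $\delta\to0$ proves the stated expansion, with $Z^\star=\sqrt Tu^\top G(X)v$. The risk bound is the H\'ajek--Le Cam minimax theorem for locally asymptotically normal experiments (van der Vaart and Wellner, 1996, Theorem 3.11.5). \qed

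\subsection{Proof of Theorem \ref{thm:eff}}\label{pf:eff}

We have
$$
\psi_\eta^{[1]}(x,y)=\frac{\eta^2-xy}{(x^2+\eta^2)(y^2+\eta^2)}\qquad(x\ne y).
$$
The term in $xy$ integrates to zero by symmetry. With $m=\int(s^2+\eta^2)^{-1}d\mu$, this gives
\begin{equation}\label{eq:bridge}
b(\psi_\eta)=m(\gamma\eta^2m+1-\gamma)>0 .
\end{equation}
By Lemma \ref{l:rank}, $\hat b_j\to_pb_j=b(\psi_{\eta_j})$ and $\hat\Sigma\to_p\Sigma$, the Gram matrix of the $\psi_{\eta_j}$ in $L^2(\mu)$. A nontrivial combination of these rational functions has finitely many zeros, so $\Sigma$ is nonsingular. Thus $\hat I_J\to_pI_J=b^\top\Sigma^{-1}b$.

Let $\psi^{(J)}=\sum_j(\Sigma^{-1}b)_j\psi_{\eta_j}$. It satisfies \eqref{eq:K}, and $b(\psi^{(J)})=\|\psi^{(J)}\|_\mu^2=I_J$. Since $Z(\cdot)$ is linear, Theorem \ref{thm:var} gives
$$
\sqrt{N_1T_1}(\hat\tau^{(J)}-\tau)=Z(\psi^{(J)})/I_J+o_p(1)\to_d\cN(0,1/I_J).
$$

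If $I(\mu)<\infty$, then $b(\cdot)$ extends to a functional on $L^2(\mu)$ with squared norm $I(\mu)$. The number $I_J$ is the squared norm of its restriction to the span of $\psi_{\eta_1},\dots,\psi_{\eta_J}$. It remains to show that the $\psi_{\eta_j}$ span a dense subspace.

Suppose $f\in L^2(\mu)$ is orthogonal to all of them. The function $z\mapsto\int sf(s)(s^2+z)^{-1}d\mu(s)$ is analytic off $(-\infty,0]$, and its zeros $\eta_j^2$ accumulate in that domain. It therefore vanishes identically. By Stieltjes inversion, $sf(s)=0$ almost everywhere, so $f=0$. Hence $I_J\uparrow I(\mu)$. The statement for slowly growing $J$ follows by a diagonal argument, and coverage follows from Slutsky's theorem. \qed

\subsection{Proof of Proposition \ref{prop:ex}}\label{pf:ex}

Let $g(\eta)=\int\eta(s^2+\eta^2)^{-1}d\mu$, and let $g_0$ be the same function for $\sigma=0$. We use two known limits.

First, the squared singular values of $\Gamma\Lambda^\top/N$ converge to the Fuss--Catalan law (Alexeev et al., 2010). The generating function of its moments solves $B(z)=1+zB(z)^3$. Since $\eta g_0(\eta)=B(-\eta^{-2})$ for large $\eta$, analytic continuation gives $\eta g_0(1+g_0^2)=1$ for all $\eta>0$.

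Second, for square matrices the equation of Dozier and Silverstein (2007) reads $g(\eta)=g_0(\eta+\sigma^2g(\eta))$. Thus $\mu_1$ is a free convolution with a semicircle law, and it has compact support and a density (Biane, 1997). Combining the two limits,
\begin{equation}\label{eq:FC}
\eta+\sigma^2g=a:=\frac1{g(1+g^2)},\qquad\text{and in particular }g(\eta)\le\eta^{-1/3}.
\end{equation}

\paragraph{Ridge.}
By \eqref{eq:bridge}, $b(\psi_\eta)=g^2$. Direct differentiation gives $\|\psi_\eta\|_\mu^2=(g/\eta+g')/2$. Differentiating \eqref{eq:FC} gives $-g/g'=\eta+d$, where $d=2ag^2/(1+g^2)+2\sigma^2g$. Hence
$$
V(\psi_\eta)=\frac{d}{2g^3\eta(\eta+d)}\ \ge\ \frac{1+g^2}{1+3g^2}\ \ge\ \frac13 .
$$
The first inequality uses $\eta\le a$ and $d\ge2ag^2/(1+g^2)$.

\paragraph{Nuclear norm.}
By \eqref{eq:FC}, $\mu([0,t])\le2tg(t)\le2t^{2/3}$. For the odd function equal to $\min(s,c)$ on $[0,\infty)$, we have $0\le\psi^{[1]}(x,y)\le\min\{1,2c/\max(|x|,|y|)\}$. For independent $x,y\sim\mu_1$,
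$$
\E\frac1{\max(|x|,|y|)}\le\int_0^1\frac{4t^{4/3}}{t^2}\,dt+1=13 .
$$
So $b(\psi)\le\min(1,26c)$. Since $\mu([0,1/8])\le1/2$, we have $\|\psi\|_\mu^2\ge\min(c,1/8)^2/2$. Hence $V\ge1/1352$.

\paragraph{Principal components.}
If $\psi(s)=s$ on the support of $\mu$, then $b(\psi)=1$ and $V=\int s^2d\mu=1+\sigma^2$.

\paragraph{The bound.}
Let $J=\lfloor\frac12\log_2(1/\sigma)\rfloor$, $\eta_j=8^{-j}$ and $\psi=\sum_{j=1}^J\eta_j^{2/3}\psi_{\eta_j}$. For $j\le J$ we have $\eta_j\ge\sigma^{3/2}$, so $\sigma^2g(\eta_j)\le\eta_j$. By \eqref{eq:FC}, $g(1+g^2)\ge1/(2\eta_j)\ge4$ at $\eta_j$. Hence $g(\eta_j)\ge1$ and $g(\eta_j)^3\ge1/(4\eta_j)$. It follows that $b(\psi)\ge4^{-2/3}J$.

For $\eta_j\le\eta_k$,
$$
\int\psi_{\eta_j}\psi_{\eta_k}\,d\mu\le g(\eta_k)/\eta_k\le\eta_k^{-4/3}.
$$
Thus $\|\psi\|_\mu^2\le\sum_{j,k\le J}4^{-|j-k|}\le5J/3$. We conclude that $I(\mu)\ge\frac35\,4^{-4/3}J\ge J/11$. \qed

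\subsection{Proof of Proposition \ref{prop:single}}\label{pf:single}

Let $\mathcal U$ be the orthogonal complement of the constant vector and the columns of $L$. Define $\mathcal V$ in the same way from the rows. Both have codimension $o(T)$. Rotations of $\mathcal U$ and $\mathcal V$ that fix their complements preserve $L$, commute with centering, and preserve the law of $H$. They therefore preserve the law of $\tilde X$.

Write $u=u_0+u_1$ and $v=v_0+v_1$, with $u_1\in\mathcal U$, $v_1\in\mathcal V$, $\|u_0\|=\lambda$ and $\|v_0\|=\lambda'$. Let $\tilde M=\psi(\tilde X)$, with $\psi$ odd, bounded and continuous. Then
$$
|u_0^\top\tilde Mv_0|\le\|\psi\|_\infty\lambda\lambda',\qquad
\E(u_0^\top\tilde Mv_1)^2\le\frac{\|\psi\|_\infty^2\lambda^2}{\dim\mathcal V},
$$
and similarly for $u_1^\top\tilde Mv_0$. All three terms are $o_p(T^{-1/2})$.

The compression of $\tilde M$ to $\mathcal U\times\mathcal V$ is bi-invariant. By Lemma \ref{l:rank}, its squared Frobenius norm is $N\|\psi\|_\mu^2+o_p(T)$. Lemma \ref{l:haar}(i) gives $\sqrt Tu^\top\tilde Mv\to_d\cN(0,\|\psi\|_\mu^2)$. Lemma \ref{l:haar}(ii), applied to the compressions of the diagonal blocks of $f(\tilde X^\sharp)$, shows that $(\tilde X,u,v)$ is isotropic. The expansion step of Appendix \ref{pf:var} and the proof of Theorem \ref{thm:eff} now apply, with $\sqrt Tu^\top\psi(\tilde X)v$ in place of $Z(\psi)$. \qed

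\end{document}
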